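\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ASEP}{\mathrm{ASEP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The spectral gap of open ASEP via second--class particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit of the spectral gap of the asymmetric simple exclusion process with two open boundaries. The result holds throughout the low and high density phases, for all four boundary rates and every asymmetry. It proves the leading order of the Bethe ansatz prediction of de Gier and Essler, including the dynamical transition inside each phase. We also show that the limit is a lower bound for the gap at every finite length.

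The gap is the decay rate of a second--class particle. The proof uses reversible weights on particle labels to convert the survival of this particle into a large deviation of two currents.
\end{abstract}

\section{Introduction}
The open asymmetric simple exclusion process (ASEP) is a basic example of a particle system held out of equilibrium. Particles drift along a segment of length $L$, with at most one at each site, and are exchanged with a reservoir at each end. The stationary measure is known exactly \cite{DEHP}, and has a low density phase, a high density phase and a maximal current phase. The rate at which this measure is approached is the spectral gap. The generator is not self--adjoint, so the usual variational bounds on the gap are unavailable.

In \cite{DS}, a formula for the gap was proposed by treating a domain wall as a random walk. De Gier and Essler \cite{dGE05,dGE06,dGE08} then computed the gap from the Bethe ansatz. They found that the domain wall formula is correct in only part of the low and high density phases, and that the gap has transitions which the stationary measure does not see. Their derivation assumes a particular arrangement of the Bethe roots, identified on small systems. The transition was later confirmed numerically \cite{PBE}. Rigorously, the mixing time in these phases is of order $L$ \cite{GNS}, with cutoff in the totally asymmetric case \cite{ES}. These results concern times proportional to $L$, and do not identify the gap. Some eigenvalues can be computed on special surfaces in the parameter space \cite{KJS,S23}. To our knowledge, the limit of the gap has not been proved on any open set of parameters, even for totally asymmetric jumps.

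This paper will determine the limit in both phases, without the Bethe ansatz. One step of the upper bound uses the two--type duality of \cite{K}, which builds on \cite{S97,CGRS} (see also \cite{BeS}). The generator of ASEP with several particle types commutes with a quantum group operator that replaces one type by another, and this yields explicit weights and duality functions. The reservoirs break the symmetry, but the same weights follow from detailed balance, and they control one second--class particle for arbitrarily long times.

Several other ingredients have a history. Weighting the label of a second--class particle by a geometric measure is due to Bal\'azs and Sepp\"al\"ainen \cite{BS}. The exponential identity for the current in Lemma \ref{reversal} is an open boundary version of those in \cite{EJS,LS}. The costs of atypical currents were predicted in \cite{BD,dGE11}, and obtaining such costs by time reversal is in the spirit of the Jensen--Varadhan theory \cite{V}.

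Section \ref{Overview} describes the process and states the result. Section \ref{Symmetry} collects the exact identities. Section \ref{Lower} proves the lower bound on the gap, and Section \ref{Upper} proves the matching upper bound.

\section{Overview}\label{Overview}
\subsection{Description}
A configuration is $\eta\in\{0,1\}^L$. Particles jump right at rate $p$ and left at rate $q$, where $p>q\geq0$. We set $\tau=q/p$ and choose the unit of time so that
$$p-q=1.$$
At site $1$, particles enter at rate $\alpha>0$ and leave at rate $\gamma\geq0$. At site $L$, they leave at rate $\beta>0$ and enter at rate $\delta\geq0$. Let $a,b\geq0$ be the larger roots of
$$\alpha a^2-(1-\alpha+\gamma)a-\gamma=0,\qquad \beta b^2-(1-\beta+\delta)b-\delta=0.$$
The reservoir densities are $\rho_-=1/(1+a)$ and $\rho_+=b/(1+b)$. The low density phase is $a>\max(1,b)$, and the high density phase is $b>\max(1,a)$. When $a,b>0$,
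\begin{equation}\label{rates}
\alpha=\frac{\gamma}{a}+\frac1{1+a},\qquad \beta=\frac{\delta}{b}+\frac1{1+b}.
\end{equation}
We keep $p,q,\gamma,\delta$ fixed, and write $\ASEP(a',b')$ for the process whose rates $\alpha,\beta$ are given by \eqref{rates} with $a',b'$. Lowering $a'$ raises $\alpha$, and lowering $b'$ raises $\beta$. (If $b=0$, then $\delta=0$ and $\beta\geq1$.)

Bond $x\in\{0,\ldots,L\}$ lies between sites $x$ and $x+1$. Each bond has a forward and a backward Poisson clock, whose rings attempt to move a particle across it to the right and to the left. All processes use the same clocks, and a larger $\alpha$ or $\beta$ is realized by an extra forward clock. The height function satisfies $H(t,x-1)-H(t,x)=\eta_t(x)$, and $J_t(x)=H(t,x)-H(0,x)$ is the net current across bond $x$. At an interior bond, forward and backward rings replace $H(x)$ by
\begin{equation}\label{update}
\min\{H(x-1),H(x+1)+1\}\qquad\text{and}\qquad\max\{H(x-1)-1,H(x+1)\}
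\end{equation}
respectively. At a boundary bond the missing term is omitted.

These maps are monotone and commute with adding constants. So $H(t,x)$ increases with the initial height, increases when forward rings are added, and decreases when backward rings are added. Functions of the clocks with the last two properties are called \emph{increasing}. By the Harris inequality \cite[Theorem 20.4]{LP}, two square--integrable increasing functions are nonnegatively correlated.

\subsection{Gap results}
Let $\gap_L$ be the minimum of $-\mathrm{Re}\,z$ over the nonzero eigenvalues $z$ of the generator. For $a>\max(1,b)$ define, with $1/0=\infty$,
\begin{equation}\label{G}
y=\min\left\{\frac1\tau,\ a^{2/3},\ \sqrt{\frac ab}\right\},\qquad c=\max\{b,y^{-1/2}\},\qquad
G=\frac1{1+a}-\frac y{a+y}+\frac1{1+c}-\frac1{1+yc}.
\end{equation}

\begin{theorem}\label{main}
Suppose that $a>\max(1,b)$. Then

(1) $\gap_L\geq G$ for every $L\geq1$.

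(2) $\lim_{L\to\infty}\gap_L=G$.

\noindent If $b>\max(1,a)$, the same holds with $a$ and $b$ exchanged.
\end{theorem}

The last sentence follows by exchanging particles with holes and reflecting the lattice, so from now on $a>\max(1,b)$. There are four regions:
$$
\begin{array}{lll}
\text{I.}& b\geq a^{-1/3},\ b\geq\tau^2a: & G=\dfrac1{1+a}+\dfrac1{1+b}-\dfrac2{1+\sqrt{ab}},\\[3mm]
\text{II.}& b\leq a^{-1/3},\ a\leq\tau^{-3/2}: & G=\dfrac1{1+a}+\dfrac1{1+a^{-1/3}}-\dfrac2{1+a^{1/3}},\\[3mm]
\text{III.}& \tau^{1/2}\leq b\leq\tau^2a: & G=\dfrac1{1+a}-\dfrac1{1+\tau a}+\dfrac1{1+b}-\dfrac\tau{\tau+b},\\[3mm]
\text{IV.}& b\leq\tau^{1/2},\ a\geq\tau^{-3/2}: & G=\dfrac1{1+a}-\dfrac1{1+\tau a}+(\sqrt p-\sqrt q)^2.
\end{array}
$$
Regions III and IV occur only when $q>0$. The totally asymmetric case reads as follows.

\begin{corollary}
Let $p=1$, $q=\gamma=\delta=0$ and $\alpha<\min(\beta,1/2)$. Put $\tilde\beta=\min\{\beta,(1+a^{-1/3})^{-1}\}$, where $a=1/\alpha-1$. Then
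$$\lim_{L\to\infty}\gap_L=\alpha+\tilde\beta-\frac2{1+\sqrt{(1/\alpha-1)(1/\tilde\beta-1)}}.$$
\end{corollary}

\noindent\textbf{Remark}. The corollary is the prediction of \cite{dGE05,dGE06}, and the Bethe ansatz analysis for $q>0$ is in \cite{dGE08}. Those papers also predict finite--size corrections, and the rate at which the gap closes outside the two phases. These questions are not treated here.

\subsection{Construction}
Two coupled copies of the process that differ at one site continue to differ at one site $X_t$, the second--class particle, until a boundary ring makes them equal. Let $s(t)$ be the probability that $X$ survives until time $t$, maximized over initial states.

\begin{lemma}\label{survival}
Two coupled copies differ at time $t$ with probability at most $Ls(t)$, and
$$\gap_L=-\lim_{t\to\infty}\frac1t\log s(t).$$
\end{lemma}
\begin{proof}
Any two configurations are joined by at most $L$ single--site changes, which gives the first claim. An eigenfunction with eigenvalue $z\neq0$ is not constant, so the first claim implies $e^{t\,\mathrm{Re}\,z}\leq C_Ls(t)$. Conversely, a survival probability is the difference between the expected particle numbers of the two copies. The chain is irreducible, so this is at most a polynomial in $t$ times $e^{-t\,\gap_L}$.
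\end{proof}

To estimate $s(t)$, we place $X$ among the discrepancies between $\eta$ and a process $\zeta\geq\eta$ with a stronger left reservoir. If $X$ survives, then every discrepancy that exits on the right must first pass $X$. By detailed balance, each passage costs a factor $\tau$. So there are three costs, for speeding up $\eta$, for slowing down $\zeta$, and for the remaining difference of currents.

Here are the optimal values. Write $j(\rho)=\rho(1-\rho)$ and $\kappa(a,b)=\frac b{1+b}-\frac1{1+a}$, and set
$$\lambda=\log y,\qquad\rho_1=\frac y{a+y},\qquad\rho_2=\frac1{1+yc},\qquad j_i=j(\rho_i),$$
$$I_1=\lambda j_1-\kappa(a,y/a),\qquad I_2=-\lambda j_2-\kappa(1/(yc),c).$$
From \eqref{G},
\begin{equation}\label{relations}
y>1,\qquad yc^2\geq1,\qquad y\leq ac,\qquad y^2c\leq a.
\end{equation}
Therefore $\rho_-<\rho_1\leq\rho_2<1/2$, and
\begin{equation}\label{split}
G=-\kappa(a,y/a)-\kappa(1/(yc),c)=I_1+I_2+\lambda(j_2-j_1).
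\end{equation}
In regions I and II we have $y^2c=a$, so that $j_1=j_2$. In regions III and IV we have $y=1/\tau$.

\section{Symmetry}\label{Symmetry}
\subsection{Changing the type of a particle}
Three coupled configurations $\eta\leq\hat\eta\leq\zeta$ form a word $\xi$, with type $1$ on $\eta$, type $2$ on $\hat\eta-\eta$, type $3$ on $\zeta-\hat\eta$, and holes elsewhere. The order of priority is $1,2,3$, hole. Neighbors exchange at rate $p$ if the left one has higher priority, and at rate $q$ if it has lower priority. On linear combinations of words, define
$$E\xi=\sum_{x:\,\xi_x=3}\tau^{\#\{z>x:\ \xi_z=3\}}\,\xi^{x\to2},$$
where $\xi^{x\to2}$ has the letter at $x$ changed to $2$. Up to diagonal factors, $E$ is the iterated co--product of a Chevalley generator of the quantum group, as in \cite{K}.

\begin{proposition}\label{commutes}
The operator $E$ commutes with the forward generator of every interior bond.
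\end{proposition}
\begin{proof}
A term of $E$ acting outside the bond depends on the bond only through its number of $3$'s, which is conserved. Consider the terms acting inside the bond. They send $33$ to a multiple of $\tau\cdot23+32$, and the generator annihilates both vectors because $\tau p=q$. They send $23$ and $32$ to the same multiple of $22$. Finally, types $2$ and $3$ have the same exchange rates with every other letter.
\end{proof}

The $\tau$--exponential of $E$, applied to a word without $2$'s, gives each choice of type $2$ particles the weight $\tau^n$. Here $n$ counts the pairs in which a $2$ is to the left of a $3$. We now put these weights in a form that allows reservoirs.

Let $\eta\leq\zeta$, where $\zeta$ may have an extra forward clock at bond $0$. Sites of $\zeta-\eta$ are called \emph{discrepancies}. Put $D=H^\zeta-H^\eta$, which is nonincreasing in $x$, and give a discrepancy at site $x$ the \emph{rank} $D(t,x)$. Ranks increase from right to left, and are preserved by the jumps of $(\eta,\zeta)$. Discrepancies are created only at bond $0$. They can disappear at either end, and $D(t,L)-D(0,L)$ counts those that have exited on the right.

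Let $\hat\eta$ use the same clocks as $\eta$, and call the discrepancies of type $2$ \emph{marked}. A rank that exits on the right keeps its mark forever. Condition on the path of $(\eta,\zeta)$. While ranks $k+1$ and $k$ are on adjacent sites and exactly one is marked, the mark moves from $k+1$ to $k$ at rate $p$, and from $k$ to $k+1$ at rate $q$.

Let $\pi_{s,t}(R,R')$ be the conditional probability that the marked set goes from $R$ at time $s$ to $R'$ at time $t$, with no mark lost at bond $0$. Let $\hat\pi_{t,s}(R',R)$ be the same probability for marks that move with the same rates along the time--reversed path of $(\eta,\zeta)$. Write $|R|$ for the sum of the ranks in $R$.

\begin{lemma}\label{ranks}
If $\tau>0$, then
$$\pi_{s,t}(R,R')=\tau^{|R'|-|R|}\,\hat\pi_{t,s}(R',R)\leq\tau^{|R'|-|R|}.$$
If $\tau=0$, the upper bound holds whenever $|R'|\geq|R|$, with $0^0=1$.
\end{lemma}
\begin{proof}
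Between jumps of $(\eta,\zeta)$, the generator of the marks is a sum of exchanges. Each is reversible for the weight $\tau^{|R|}$, by the identity $\tau p=q$ of Proposition \ref{commutes}. At a jump, the kernel is multiplied by a diagonal projection which removes the sets containing a rank that is absent on the left. Thus $\pi_{s,t}$ is a product of self--adjoint factors, and its adjoint is the product in the opposite order. When $\tau=0$, marks only move to lower ranks.
\end{proof}

We also need the duality for two particle types \cite{K,BeS}, with one dual particle.

\begin{lemma}\label{duality}
Let $\tau>0$, and consider ASEP on $\mathbb Z$ with finitely many particles $\eta$ and a second--class particle $X$. Let $W$ be a random walk from $x$ that jumps left at rate $p$ and right at rate $q$. Then
$$\EE\left[\tau^{H^\eta(t,x)}1_{\{X_t\leq x\}}\right]=\EE\left[\tau^{H^\eta(0,W_t)}1_{\{X_0\leq W_t\}}\right].$$
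\end{lemma}
\begin{proof}
The generator sends $u(x)=\tau^{H(x)}$ to
$$(\eta(x+1)-\eta(x))u(x)=p(u(x-1)-u(x))+q(u(x+1)-u(x)).$$
Apply this to $H^\eta(x)$ and to $H^\eta(x)-1_{\{X\leq x\}}$, which is the height of $\eta$ with $X$ added, and subtract.
\end{proof}

\subsection{Time reversal}
In this subsection $a,b>0$ are arbitrary. Fix a bond $x_*$. Let $\nu$ be the product measure with density $\rho_-$ to the left of $x_*$ and $\rho_+$ to its right. Let $\PP^*$ be the open ASEP with left jumps at rate $p$, right jumps at rate $q$, entry and exit rates $b\beta,\delta/b$ at site $L$, and exit and entry rates $a\alpha,\gamma/a$ at site $1$. By \eqref{rates}, its mirror image is an open ASEP whose left reservoir has density $\rho_+$ and whose right reservoir has density $\rho_-$.

\begin{lemma}\label{reversal}
For every nonnegative function $\Phi$ of the path on $[0,t]$,
$$\EE_\nu\left[(ab)^{J_t(x_*)}\,\Phi(\text{path})\right]=e^{\kappa(a,b)t}\,\EE^*_\nu\left[\Phi(\text{reversed path})\right].$$
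In particular, $\EE[(ab)^{J_t(x)}]\leq C_Le^{\kappa(a,b)t}$ for every initial condition and every bond $x$.
\end{lemma}
\begin{proof}
Put $m(H)=a^{-H(0)}b^{-H(L)}$. The rates of the two processes satisfy $m(H)r(H,H')=m(H')r^*(H',H)$. The total jump rate of $\PP^*$ exceeds that of $\PP$ by $\eta(L)-\eta(1)$ in the interior. By \eqref{rates}, it exceeds it by $\eta(1)-\rho_-$ at the left end and by $\rho_+-\eta(L)$ at the right end. The sum is the constant $\kappa(a,b)$.

So $m(H_0)$ times the density of a path equals $e^{\kappa t}m(H_t)$ times the $\PP^*$--density of its reversal. Since $m(H)$ is proportional to $(ab)^{-H(x_*)}\nu(\eta)$, the identity follows. The last claim holds because $\nu$ has full support and currents across different bonds differ by at most $L$.
\end{proof}

\section{The lower bound}\label{Lower}
Put $a'=1/(yc)$, so that $a'<1<a$. Start $X$ from any state, and let $\eta$ be the configuration without $X$. Consider four coupled processes:
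$$\eta\ \text{(the original rates)},\qquad\zeta\sim\ASEP(a',b),\qquad\eta^+\sim\ASEP(a,c),\qquad\zeta^+\sim\ASEP(a',c).$$
Here $\zeta$ has the original right boundary rates. Initially $\eta^+=\eta$, while $\zeta=\zeta^+$ equals $\eta$ with $X$ added. Then $\eta\leq\zeta\leq\zeta^+$ and $\eta\leq\eta^+\leq\zeta^+$ at all times. Set
$$N_t=J^\zeta_t(L)-J^\eta_t(L),\qquad N^+_t=J^{\zeta^+}_t(L)-J^{\eta^+}_t(L).$$

\begin{lemma}\label{quadrangle}
$N_t$ stochastically dominates $N^+_t$.
\end{lemma}
\begin{proof}
Call the sites of $\zeta^+-\eta$ \emph{open}. Split each interior forward clock into parts of rates $q$ and $p-q$. At a bond joining two open sites, let $\eta^+$ treat the rate $q$ part as a backward ring, and the backward clock as a forward ring. This does not change the law of $(\eta,\zeta)$ or of $(\eta^+,\zeta^+)$.

Let $n=H^\zeta-H^\eta$ and $n^+=H^{\zeta^+}-H^{\eta^+}$, both normalized to vanish at $(0,L)$. Initially they are equal, and we check that a ring at a bond $x$ preserves $n\geq n^+$. Both functions decrease by $0$ or $1$ across an open site, and are constant across other sites. So if a site adjacent to $x$ is not open after the ring, the inequality at $x$ is inherited from a neighboring bond. Three cases remain.

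If $x$ is interior and joins two open sites, then each of $n,n^+$ is updated by one of the maps \eqref{update}. Either they use the same map, or $n$ uses the first and $n^+$ the second. Both possibilities preserve the order.

If $x=0$ and site $1$ is open after the ring, then the ring came from the extra clock of $\zeta,\zeta^+$. Hence $n(0)=n(1)+1\geq n^+(1)+1\geq n^+(0)$.

If $x=L$ and site $L$ is open after the ring, then the ring came from the extra clock of $\eta,\zeta$. Hence $n(L)=n(L-1)\geq n^+(L-1)\geq n^+(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Regard $X$ as the only mark among the discrepancies of $(\eta,\zeta)$, with initial rank $0$. If it is alive at time $t$, its rank is at least $N_t\geq0$. Use Lemma \ref{ranks}, then $\tau\leq1/y$, then Lemma \ref{quadrangle}:
$$(1-\tau)\,\PP(X\text{ alive at time }t)\leq\EE\,\tau^{N_t}\leq\EE\,y^{-N_t}\leq\EE\,y^{-N_t^+}.$$
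Both currents in $N^+_t$ are increasing functions of the clocks. By the Harris inequality,
$$\EE\,y^{-N^+_t}\leq\EE\left[y^{-J_t^{\zeta^+}(L)}\right]\,\EE\left[y^{J_t^{\eta^+}(L)}\right].$$
Since $a'c=1/y$, Lemma \ref{reversal} bounds the first factor by $C_Le^{\kappa(a',c)t}$. Since $y/a\leq c$ by \eqref{relations}, the current of $\eta^+$ is at most that of $\ASEP(a,y/a)$. So Lemma \ref{reversal} bounds the second factor by $C_Le^{\kappa(a,y/a)t}$. By \eqref{split}, $s(t)\leq C_Le^{-Gt}$, and Lemma \ref{survival} finishes the proof.
\end{proof}

\section{The upper bound}\label{Upper}
\subsection{Reduction to times of order $L$}
\begin{lemma}\label{harnack}
There is a constant $C$, depending only on the rates, such that $\gap_L\leq(CL-\log s(t))/t$ for all $L$ and $t>0$.
\end{lemma}
\begin{proof}
We show that the process $(\eta,X)$ goes from any state to any other, in a fixed time $t_0=O(L)$, with probability at least $e^{-CL}$. Returning repeatedly to the state that attains $s(t)$ then gives $s(n(t+t_0))\geq(s(t)e^{-CL})^n$, and Lemma \ref{survival} applies. Forbidding transitions of bounded total rate for a time $O(L)$ costs a factor $e^{-O(L)}$, and we do this freely.

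First, a segment with a wall on the left and only exits, at rate $\beta$, on the right empties in time $O(L)$ with probability at least $3/4$. We use the exponential test functions familiar from \cite{LL}. Fix $\theta>1$ with $\theta q\leq p$. Let $n_x$ be the number of particles between the wall and $x$, and put $u_x=\theta^{n_x}-1$. The generator sends $u_x$ to at most
$$p(u_{x-1}-u_x)+\frac p\theta(u_{x+1}-u_x)$$
in the interior, and to $\beta(u_{x-1}-u_x)$ at the last site. So $\EE u_L(t)$ is at most $\theta^L$ times the probability that a walk with leftward drift has not yet reached the wall. This is below $(\theta-1)/4$ at a time $O(L)$. In the same way, a segment with a wall on the right and only entries on the left fills in time $O(L)$.

Now forbid the transitions of rates $\gamma$ and $\delta$, and freeze $X$ until all sites to its left are full. Next allow $X$ to move only by being overtaken from the left, until it reaches site $1$. Then freeze it until the other sites are empty. This reaches the state $\xi_1$, with $X$ alone at site $1$, where the process can be held. From $\xi_1$ we reach the state $\xi_L$, with $X$ alone at site $L$, by allowing only right jumps of $X$.

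Finally, transpose all the rates between states in which $X$ is alive. The result is the mirror image of a process of the same kind, with entry rate $\beta$ and exit rate $\alpha$. Its total jump rate differs from the original by $O(1)$, because the numbers of ascents and descents of a word with a single $X$ differ by $O(1)$. By the previous paragraph, it goes from any state $\xi$ to $\xi_L$ with probability $e^{-O(L)}$. Reversing these paths takes the original process from $\xi_L$ to $\xi$ with probability $e^{-O(L)}$.
\end{proof}

It therefore suffices to prove that, for every integer $K\geq1$,
\begin{equation}\label{goal}
\liminf_{L\to\infty}\frac1L\log s(KL)\geq-KG-2\lambda.
\end{equation}
Indeed, this gives $\limsup_L\gap_L\leq G+(C+2\lambda)/K$.

\subsection{Notation}
Write $h(t,x)=H(Lt,\lfloor Lx\rfloor)/L$ for $x\in[0,1]$. Inequalities between rescaled heights are understood up to a uniform $o(1)$, with probability tending to $1$ as $L\to\infty$. Let $g_\rho(t,x)=j(\rho)t-\rho x$. We use three standard facts.

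\medskip\noindent\textbf{(H1) Finite speed.} For every $M$ there is $v\geq1$ with the following property. For fixed $d>0$, outside an event of probability $e^{-MdL}$, there is no chain of $vdL$ successive rings at equal or neighboring bonds within time $dL$. This is a union bound with Poisson tails. So in rescaled time $d$, heights change by at most $vd$ and influence travels at most $vd$.

We fix $v$ for $M=|I_1|+|I_2|+1$. We take it large enough to allow for a second, independent set of clocks, which will move the marks.

\medskip\noindent\textbf{(H2) The hydrodynamic limit} \cite{R}. For ASEP on $\mathbb Z$,
$$h(t,x)=\min_z\left[h(0,z)+t\,\ell\!\left(\frac{x-z}t\right)\right]+o(1),\qquad\ell(u)=\max_{0\leq\rho\leq1}(j(\rho)-u\rho).$$
This is the integrated form of convergence to the entropy solution. It holds uniformly over initial heights, by monotonicity and compactness. By (H1), it applies on the segment for time $d$ at distance more than $vd$ from the ends.

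The formula commutes with minima and preserves $g_\rho$. Also, if $h(0,\cdot)\leq g_\rho(0,\cdot)$ at the single point $x-(1-2\rho)t$, then $h(t,x)\leq g_\rho(t,x)$.

\medskip\noindent\textbf{(H3) Comparison at a reservoir.} Let $0<\rho<1$. If $\rho_-\geq\rho$ and $h(0,\cdot)\geq g_\rho(0,\cdot)$ on $[0,2vd]$, then $h(d,\cdot)\geq g_\rho(d,\cdot)$ on $[0,vd]$. If $\rho_-\leq\rho$, the same holds for upper bounds. At the right end, lower bounds are preserved if $\rho_+\leq\rho$, and upper bounds if $\rho_+\geq\rho$.

To see this, take both reservoirs at density $\rho$. By Lemma \ref{reversal}, the Bernoulli measure is then stationary. Its height follows $g_\rho$ in the interior by (H2), and hence up to the ends by stationarity. Now use monotonicity in $\alpha$, in $\beta$ and in the initial height.

\begin{lemma}\label{passive}
An open ASEP started from the Bernoulli measure of density $\rho\in(0,1)$ follows $g_\rho$, on bounded time intervals, in each of the following cases:

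(i) $\rho<1/2$, $\rho_-=\rho$ and $\rho_+\leq1-\rho$;

(ii) $\rho>1/2$, $\rho_+=\rho$ and $\rho_-\geq1-\rho$.
\end{lemma}
\begin{proof}
By particle--hole symmetry it is enough to treat (i). Fix $x_1<1$, and use time steps $d$ with $2vd<1-x_1$. The bound $h\leq g_\rho$ on $[0,x_1]$ is preserved by (H2) and (H3), because $1-2\rho>0$. It extends to $h(t,x)\leq g_\rho(t,x_1)$ for $x\geq x_1$, since $h$ is nonincreasing in $x$.

For a lower bound, take the minimum of $g_\rho$ and the translate of $g_{1-\rho}$ that crosses it at $x_1$. As $j(\rho)=j(1-\rho)$, the crossing point does not move. This bound is preserved by (H2) and (H3). Let $x_1\to1$.
\end{proof}

\subsection{Construction}
Let $d>0$ be small, with $1/d$ an integer. Put $w=20vd$ and $\Delta=1-\rho_1-\rho_2>0$. Put $x_*=1$ if $c=b$, and $x_*=1-10vd$ if $c>b$. Define
$$g=g_{\rho_1},\qquad f=g_{1-\rho_2},\qquad V(t,x)=f(t,x)+(1-2\rho_2)(x-x_*)_+.$$
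For a tolerance $\varepsilon_L$ we define two events. Both refer to the original boundary rates and to rescaled time $d$.
\begin{itemize}
\item $A^+$: the process started from a lattice approximation of $g(0,\cdot)$, using only the clocks in $[0,3vd]$, satisfies $h(d,\cdot)\geq g(d,\cdot)-\varepsilon_L$ on $[0,2vd]$.
\item $A^-$: the process started from a lattice approximation of $V(0,\cdot)$, using only the clocks within $3vd$ of $x_*$, satisfies $h(d,\cdot)\leq V(d,\cdot)+\varepsilon_L$ within $2vd$ of $x_*$.
\end{itemize}
The event $A^+$ is increasing, $A^-$ is decreasing, and they are independent.

\begin{lemma}\label{events}
We have $I_1,I_2\geq0$. For some $\varepsilon_L\to0$,
$$\PP(A^+)\geq e^{-dLI_1-o(L)},\qquad\PP(A^-)\geq e^{-dLI_2-o(L)}.$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{reversal} to $\ASEP(a,y/a)$ at bond $0$. Then $\nu$ has density $\rho_1$. In the mirror image of $\PP^*$, the left reservoir has density $\rho_1$ and the right reservoir has density $1/(1+a)<\rho_1$. By Lemma \ref{passive}(i), this process keeps its profile and carries current $j_1$.

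Let $\Phi$ be the indicator that $h$ stays within $\varepsilon$ of $g$ up to time $d$. Then $\EE^*_\nu\Phi(\text{reversed path})\to1$, while $y^{J_{dL}(0)}\leq e^{\lambda L(j_1d+2\varepsilon)}$ when $\Phi=1$. Hence
$$\EE_\nu\Phi\geq\tfrac12e^{-dLI_1-2\lambda\varepsilon L}.$$
In particular $I_1\geq0$. When $\Phi=1$ and (H1) holds, monotonicity gives $A^+$ with tolerance $3\varepsilon$. Failure of (H1) is negligible because $M>I_1$. Now let $\varepsilon\to0$ slowly with $L$.

For $A^-$, argue in the same way with $\ASEP(1/(yc),c)$ at the bond $\lfloor Lx_*\rfloor$. The height profile of $\nu$ is $V(0,\cdot)$, and the weight is $y^{-J}$. Near $x_*$, this process has the same clocks as the original one. It remains to check that $\PP^*$ keeps its profile, with current $j_2$.

If $c=b$, then $\nu$ has density $1-\rho_2$. In the mirror image, the right reservoir has this density, and the left reservoir has density $c/(1+c)$. This is at least $\rho_2$ because $yc^2\geq1$, so Lemma \ref{passive}(ii) applies. If $c>b$, then $c/(1+c)=\rho_2$. The mirror image is a stationary shock from $\rho_2$ to $1-\rho_2$ with matching reservoirs, and it is preserved by (H2) and (H3).
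\end{proof}

Let $\eta$ be the original process, and let $\zeta\sim\ASEP(1/(yc),b)$ as in Section \ref{Lower}. The left reservoir of $\zeta$ has density $1-\rho_2$. Choose deterministic $\eta_0\leq\zeta_0$ whose rescaled heights converge to $g(0,\cdot)$ and $f(0,\cdot)$.

We define a new law $\QQ$ for the clocks, block by block. At each time $t\in\{0,d,\ldots,K-d\}$, the clocks of the next block are conditioned
\begin{itemize}
\item on $A^+$, if $h^\eta(t,0)<g(t,0)+2w$;
\item on $A^-$, if $h^\zeta(t,x_*)>f(t,x_*)-2w$.
\end{itemize}
All other clocks are left alone. By Lemma \ref{events},
\begin{equation}\label{density}
\frac{d\QQ}{d\PP}\leq e^{KL(I_1+I_2)+o(L)}.
\end{equation}

\begin{proposition}\label{control}
If $w<\Delta/100$, then the event
$$\mathcal G=\left\{|h^\eta-g|\leq6w\ \text{ and }\ |h^\zeta-f|\leq6w\ \text{ on }[0,K]\times[0,2/3]\right\}$$
has $\QQ$--probability tending to $1$.
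\end{proposition}
\begin{proof}
Since $M>I_1+I_2$, the conclusion of (H1) holds under $\QQ$ in every block. By the Harris inequality, the lower bounds in (H2) and (H3) remain valid near $0$ when $A^+$ is imposed. Likewise, the upper bounds remain valid near $1$ when $A^-$ is imposed. On $[w,1-w]$, neither conditioning is felt within one block.

We also use a crude estimate. The difference between a height and any of $g,f,V$ varies by at most $2w$ over one block and one of the intervals $[0,w]$, $[1-w,1]$.

Let $x^+=1$ if $c=b$, and $x^+=1-2vd$ otherwise. Let $e(t)=(j_2-j_1)t-3\Delta/4$, so that $f-e-g=\Delta(3/4-x)$. We prove by induction that at the end of each block:
\begin{align*}
&\text{(A)}\quad h^\zeta\leq V\ \text{ on }[w,x^+], &&\text{(B)}\quad h^\zeta\geq f-4w\ \text{ on }[0,1],\\
&\text{(C)}\quad h^\eta\leq g+4w\ \text{ on }[0,1-w], &&\text{(D)}\quad h^\eta\geq\min(g,h^\zeta-e)\ \text{ on }[0,1].
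\end{align*}
All four hold initially.

(A) Within $2vd$ of $x_*$, this follows from $A^-$ if it is imposed, and from the crude estimate otherwise. At other points it follows from the last statement of (H2). Indeed, the point used there lies between $x$ and $x_*$, since $\rho_2<1/2$.

(B) If $A^-$ is imposed, the crude estimate gives this on $[1-w,1]$. If not, it follows there from (H2) and (H3), because $\rho_+\leq1-\rho_2$. On $[0,1-w]$ it follows from (H2) and (H3), because the left reservoir of $\zeta$ has density $1-\rho_2$.

(C) If $A^+$ is imposed, the crude estimate gives this on $[0,w]$. If not, it follows there from (H2) and (H3), because $\rho_-\leq\rho_1$. On $[w,1-w]$, use the last statement of (H2) and $\rho_1<1/2$.

(D) By (A), (B) and the Lipschitz property, $|h^\zeta-f|\leq4w$ on $[0,1]$. So the minimum in (D) equals $g$ on $[0,2/3]$, and equals $h^\zeta-e$ on $[7/8,1]$. On $[0,w]$, use $A^+$ and (H2) if $A^+$ is imposed, and the crude estimate otherwise. On $[w,1-w]$, use that (H2) commutes with minima and that $e$ is nondecreasing. On $[1-w,1]$, the processes $\eta$ and $\zeta$ use the same clocks, so the inequality $h^\eta\geq h^\zeta-e$ is preserved by monotonicity.

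Thus $|h^\eta-g|$ and $|h^\zeta-f|$ are at most $4w$ on $[0,2/3]$ at the ends of blocks. Between these times we use (H1).
\end{proof}

\subsection{Duality}
We now prove \eqref{goal}. Put $T=KL$, and return to lattice units. The exchanges of marks are driven by independent clocks, which are not conditioned under $\QQ$. So Lemma \ref{ranks} and \eqref{density} both remain valid. On $\mathcal G$, for $t\leq T$ and $x\leq2L/3$,
\begin{equation}\label{D}
\left|D(t,x)-(j_2-j_1)t+\Delta x\right|\leq12wL.
\end{equation}

\begin{proof}[Proof of \eqref{goal} in regions I and II]
Here $j_1=j_2$. Take $w<\Delta/300$, and mark all initial discrepancies to the right of $L/3$. They are the lowest ranks, namely those below $k_1=D(0,\lfloor L/3\rfloor)$. The resulting $\hat\eta$ is a copy of the original process. Let $m=\Delta L/5$. By \eqref{D}, on $\mathcal G$,
$$D(t,1)\geq k_1+m,\qquad D(t,L)\leq k_1-m\qquad\text{for all }t\leq T.$$
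The second inequality shows that fewer discrepancies exit on the right than there are marks.

By the first inequality, a mark can be lost at bond $0$ only from a rank at least $k_1+m$. Marked sets $R'$ with the same size as the initial set $R$ correspond to partitions, of size $|R'|-|R|$. A set containing such a rank has $|R'|-|R|\geq m$. By Lemma \ref{ranks}, the conditional probability that the first loss occurs at any given jump of $(\eta,\zeta)$ is at most
$$\tau^{m/2}\prod_{i\geq1}(1-\tau^{i/2})^{-1}.$$
By (H1) there are $O(L)$ jumps at bond $0$. So, with $\QQ$--probability tending to $1$, some mark is still in the system at time $T$, and $\hat\eta_T\neq\eta_T$. Lemma \ref{survival} and \eqref{density} give $Ls(T)\geq e^{-T(I_1+I_2)-o(L)}$, and $I_1+I_2=G$ by \eqref{split}.
\end{proof}

\begin{proof}[Proof of \eqref{goal} in regions III and IV]
Here $\tau=e^{-\lambda}>0$. Since $yc\geq\sqrt y$, we have $j_2\leq1/(4\cosh^2(\lambda/4))$. Also $(\sqrt p-\sqrt q)^2=\tanh(\lambda/4)$. The inequality $u<\sinh u\cosh u$ for $u>0$ therefore gives
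$$\vartheta:=(\sqrt p-\sqrt q)^2-\lambda j_2>0.$$
Choose $\sigma<1/(10v)$, with $1/\sigma$ an integer. Take it so small that a chain of rings covers distance $L/10$ in time $\sigma L$ with $\PP$--probability at most $e^{-2\lambda L}$. Then choose $d$, with $\sigma/d$ an integer, so that $w<\Delta/300$ and $24\lambda w<\vartheta\sigma/2$.

On $\mathcal G$, by \eqref{D}, there is a discrepancy in $[L/2,3L/5]$ at time $T$. Let $k_T$ be the rank of the leftmost one. Run a single mark backward in time from $k_T$, with the kernel $\hat\pi$. It can be lost only at bond $0$.

\medskip
\noindent\emph{Claim. With $\QQ$--probability tending to $1$, the backward mark survives until time $0$.}
\medskip

Divide $[0,T]$ into steps of length $S=\sigma L$. By (H1), the mark moves at most $L/10$ in each step. It is enough to show that no step takes it from a site $x_1\in[2L/5,L/2]$ to a site $x_0\in[x_1-L/10,x_1)$. For then it is at or to the right of $2L/5$ after every step.

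Fix such $x_0,x_1$ and a step $[t,t+S]$. Write $\nabla H=H(t+S,x_1)-H(t,x_0)$. If there is a discrepancy at $(t,x_0)$, let $X$ be a second--class particle started there and run forward. The difference between the ranks at the two space--time points is $\nabla H^\zeta-\nabla H^\eta$. By Lemma \ref{ranks}, the probability that $\mathcal G$ holds and this backward step occurs is at most
\begin{equation}\label{step}
\EE_\QQ\left[1_{\mathcal G}\,\tau^{\nabla H^\eta-\nabla H^\zeta}\,1_{\{X_{t+S}=x_1\}}\right].
\end{equation}
Since $1-\rho_2>1/2$ and $x_1>x_0$, on $\mathcal G$ we have
\begin{equation}\label{zeta}
\tau^{-\nabla H^\zeta}\leq\exp\left(\lambda\left(j_2S-\tfrac12(x_1-x_0)+12wL\right)\right).
\end{equation}

In $[L/5,2L/3]$ no clock is conditioned. Use the clocks of the marks at bonds joining two discrepancies, and the original clocks at the other bonds. This gives Poisson clocks independent of the past at time $t$, and they drive $(\eta,X)$ as an ordinary ASEP with a second--class particle.

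We may therefore replace $(\eta,X)$ in \eqref{step} by the process on $\mathbb Z$ that agrees with it on this interval at time $t$ and is empty elsewhere. The replacement fails with probability at most $e^{-2\lambda L}$. The integrand is at most $e^{\lambda L}$ by \eqref{D}, so the error is at most $e^{-\lambda L}$.

Since $\rho_1<1/2$, on $\mathcal G$ the height of the new process at time $t$ satisfies
$$H(t,z)\geq H(t,x_0)-\tfrac12(z-x_0)-12wL\qquad\text{for all }z\geq x_0.$$
This condition depends only on the past at time $t$. Given that past, Lemma \ref{duality}, with $W$ started from $x_1$, gives
\begin{align*}
\EE\left[\tau^{\nabla H}1_{\{X_{t+S}\leq x_1\}}\right]&\leq e^{12\lambda wL}\,\EE\,\tau^{-(W_S-x_0)/2}\\
&=\exp\left(12\lambda wL+\tfrac\lambda2(x_1-x_0)-(\sqrt p-\sqrt q)^2S\right).
\end{align*}
Together with \eqref{zeta}, this bounds \eqref{step} by
$$e^{-\vartheta S+24\lambda wL}+e^{-\lambda L}\leq e^{-\vartheta\sigma L/2}+e^{-\lambda L}.$$
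A union bound over $x_0$, $x_1$ and the $K/\sigma$ steps proves the claim.

Every initial rank $k$ is at least $D(0,L)\geq-L$. So on $\mathcal G$ we have $k_T-k\leq(j_2-j_1)T+2L$ by \eqref{D}. Lemma \ref{ranks} now gives
$$\sum_k\pi_{0,T}(k,k_T)\geq\tau^{(j_2-j_1)T+2L}\sum_k\hat\pi_{T,0}(k_T,k),$$
where the sums are over initial ranks. Multiply by $1_{\mathcal G}$ and take expectations under $\PP$. The left side becomes at most $Ls(T)$. By the claim, the last sum times $1_{\mathcal G}$ has $\QQ$--expectation tending to $1$. Hence, by \eqref{density} and \eqref{split},
$$Ls(T)\geq\exp\left(-T\big(I_1+I_2+\lambda(j_2-j_1)\big)-2\lambda L-o(L)\right)=e^{-GT-2\lambda L-o(L)}.\qedhere$$
\end{proof}

This proves \eqref{goal} in all four regions. By Lemma \ref{harnack}, $\limsup_L\gap_L\leq G$. Together with part (1), this proves Theorem \ref{main}(2).

\end{document}
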